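# Symmetries and Branching of Planar Euclidean Minimal Spanning Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimal spanning tree of a planar Poisson process is the case $\alpha=\infty$ of Euclidean first-passage percolation. We prove two results about its scaling limits. First, they are not conformally invariant. For every diffeomorphism $\varphi$ other than a similarity, there is an annulus $\Omega$ such that, with probability close to one, the trees in $\Omega$ and in $\varphi(\Omega)$ join corresponding points by paths passing on opposite sides of the hole. Analogous statements hold in simply connected domains, for the tree with two wired boundary arcs and for invasion percolation. Second, the limiting trees are binary: the probability that two macroscopic branch points lie within distance $\epsilon$ of each other is at most a power of $\epsilon$. Neither proof requires uniqueness of the scaling limit or knowledge of any critical exponent.

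## 0. Introduction

Howard and Newman [HoN] studied a family of metrics $D_\alpha$, $1<\alpha\le\infty$, on a Poisson process. For finite $\alpha$, long geodesics are nearly straight. For $\alpha=\infty$, geodesics are the paths of the Euclidean minimal spanning forest of Aldous and Steele [AS], and they are irregular on all scales. At the end of their Subsection 1.2, Howard and Newman point to the limits of these paths, as the density of points grows, as the way to study that irregularity. This paper concerns those limits in the plane.

Let $P\subset\mathbb R^2$ be locally finite, with distinct interpoint distances. An *$r$-chain* is a finite sequence in $P$ whose steps have length at most $r$. Define a graph $T(P)$ by

$$
\{q,q'\}\in T(P)\iff\text{no finite sequence in $P$ leads from $q$ to $q'$ by steps all shorter than }|q-q'|. \tag{0.1}
$$

For finite $P$ this is the minimal spanning tree. Let $Q_\delta$ be a Poisson process of density $\delta^{-2}$. Then $T^\delta=T(Q_\delta)$ is almost surely a spanning tree [AlM, Al]. We determine which maps of the plane respect these trees in all subdomains as $\delta\to0$, and how many macroscopic branches can meet at a vertex.

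The limits of our results should be stated at the outset. We do not prove that the scaling limit is unique. Our failure of conformal invariance for the tree uses either a hole or mixed boundary conditions, and inversion invariance of the whole-plane tree remains open. We also make no progress on the larger questions of [HoN] in dimension three: the values of the fluctuation exponents and the connectivity of the forest.

Section 1 reviews earlier work and states the results. Section 2 derives them from two estimates, one on thin tubes and one on branch points. These estimates are proved in Sections 3 and 4. Section 5 contains the technical lemmas.

## 1. Spanning Trees and Their Scaling Limits

### 1.1 Trees in domains

For a bounded domain $\Omega$, the *free tree* is $T(Q_\delta\cap\Omega)$. Let $q(a)$ be its vertex nearest to $a\in\Omega$. We write $M^\delta_\Omega(a,b)$ for the polygonal curve that goes straight from $a$ to $q(a)$, follows the tree to $q(b)$, and goes straight to $b$.

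Given disjoint boundary arcs $E_0,E_1$, add a vertex $\partial$, joined to each $q$ by an edge of length $\operatorname{dist}(q,E_0\cup E_1)$. The minimal spanning tree of the enlarged graph is the *wired tree*. We say that $a$ *drains to* $E_j$ if $E_j$ is the nearer arc to the last particle on the path from $q(a)$ to $\partial$.

The *invasion* from $a$ starts with $\{q(a)\}$ and repeatedly adds the shortest edge leaving the current set within $Q_\delta\cap\Omega$. It uses only edges of the free tree. It *reaches* $E_j$ when it comes within $\sqrt\delta$ of $E_j$.

All these trees have the minimax property:

$$
\text{if two vertices are joined by an $r$-chain, the tree path between them has no edge longer than } r. \tag{1.1}
$$

Indeed, the longest edge of an offending path would violate (0.1). For the wired tree, chains may use $\partial$.

### 1.2 Previous results

Aizenman, Burchard, Newman and Wilson [ABNW] constructed subsequential scaling limits for the uniform, lattice minimal and Euclidean minimal spanning trees in the plane. They showed that the degrees in the limit are bounded. For the uniform spanning tree much more is known: the limit has maximal degree three [S] and is conformally invariant [LSW]. Two questions arise for minimal trees.

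$\bullet$ **Question 1.** Are the scaling limits conformally invariant?

$\bullet$ **Question 2.** Can four branches of a limiting tree meet at one vertex?

The closest work is that of Garban, Pete and Schramm [GPS]. For a version of the minimal spanning tree on the triangular lattice, they proved that the limit exists, is invariant under similarities, and has no points of degree five or more. They left degree four open. They expected conformal invariance to fail, because a conformal map changes the local speed of the near-critical percolation process. Wilson [W] had found numerical evidence for this failure. To our knowledge, neither question has been settled for the lattice or the Euclidean tree.

Other themes of [HoN] have advanced recently, including variance bounds [ArB], planar bigeodesics [O], and disconnection of the lattice forest in high dimensions [MSF]. We do not use those results.

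### 1.3 New results

A similarity with ratio $\lambda$ maps the trees with parameter $\delta$ exactly, in law, to those with parameter $\lambda\delta$. The first theorem shows that no other map does so even asymptotically. In Theorems 1.1 and 1.2, $\varphi$ is a $C^1$ diffeomorphism on a connected open set $U\subset\mathbb R^2$ that is not the restriction of a similarity, and $\epsilon>0$ is arbitrary.

**Theorem 1.1.** *There are doubly connected domains $\Omega,A$ with $\overline\Omega\subset A\subset U$, points $a,b\in\Omega$, and distinct homotopy classes $H,H'$ of curves from $a$ to $b$ in $A$, such that*

$$
\liminf_{\delta\to0}P\big[M^\delta_\Omega(a,b)\in H\big]\ge1-\epsilon,\qquad
\liminf_{\delta\to0}P\big[M^\delta_{\varphi(\Omega)}(\varphi(a),\varphi(b))\in\varphi(H')\big]\ge1-\epsilon .
$$

The homotopy class of a curve in $\overline\Omega$ is stable under small uniform perturbations. So no subsequential limit in $\Omega$ is carried by $\varphi$ to any subsequential limit in $\varphi(\Omega)$. The answer to Question 1 is therefore "No", already for Möbius maps.

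**Theorem 1.2.** *There are a simply connected domain $\Omega$ with $\overline\Omega\subset U$, boundary arcs $E_0,E_1$, and $a\in\Omega$, such that each of the following has probability at least $1-\epsilon$ for all small $\delta$.*

*(i) In $\Omega$, the point $a$ drains to $E_0$, and the invasion from $a$ reaches $E_0$ before $E_1$.*

*(ii) In $\varphi(\Omega)$, the point $\varphi(a)$ drains to $\varphi(E_1)$, and the invasion from $\varphi(a)$ reaches $\varphi(E_1)$ before $\varphi(E_0)$.*

A tree with four leaves has two branch vertices, which may coincide. It has four *legs*, joining the leaves to these vertices.

**Theorem 1.3.** *Let $\delta_n\to0$, and couple the trees $T^{\delta_n}$ in any way. Almost surely, there is no sequence of four-leaved subtrees of $T^{\delta_n}$ whose two branch vertices converge to a common point of $\mathbb R^2$ while the diameters of all four legs stay bounded away from zero.*

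The leaves here are arbitrary and may depend on the configuration. Thus the answer to Question 2 is also "No". The degree used in [ABNW, GPS] also counts unrelated branches that end at the same spatial point. Theorem 1.3 concerns actual branching and makes no claim about such coincidences.

## 2. Bottlenecks and Forks

We write $C_0$ and $C_1$ for small and large positive constants, whose values may change between occurrences. They never depend on $\delta$, or on the parameters $h,M,\epsilon$ below.

### 2.1 Thin tubes

Let $S$ be the circle $\mathbb R/\mathbb Z$ or the interval $[-1,2]$. Let $\Psi:S\times[-1,1]\to\mathbb R^2$ be a $C^1$ embedding with nonvanishing Jacobian. Its *width* is

$$
w(s)=\frac{|\det D\Psi(s,0)|}{|\partial_s\Psi(s,0)|}. \tag{2.1}
$$

Near $\Psi(s,0)$, the set $\Psi(S\times(-h,h))$ is approximately a straight strip of half-width $hw(s)$. We consider two cases.

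- **Ring.** Here $S$ is the circle and $\Omega_h=\Psi(S\times(-h,h))$. Fix distinct points $a=\Psi(s_a,0)$ and $b=\Psi(s_b,0)$. Let $I,I'$ be the two closed arcs of $S$ with endpoints $s_a,s_b$.
- **Channel.** Here $S=[-1,2]$, $\Omega_h=\Psi((0,1)\times(-h,h))$, and $E_j=\Psi(\{j\}\times[-h,h])$. Fix $a=\Psi(s_a,0)$ with $0<s_a<1$. Let $I=[0,s_a]$ and $I'=[s_a,1]$.

The next theorem says that the tree takes the route whose narrowest place is wider, regardless of its length.

**Theorem 2.1.** *Suppose $\min_Iw>\min_{I'}w$. Then $\lim_{h\to0}\liminf_{\delta\to0}P[F]=1$ for the following event $F$.*

*(i) In a ring: $M^\delta_{\Omega_h}(a,b)$ is homotopic in $\Psi(S\times(-1,1))$ to the central curve $\Psi(I\times\{0\})$.*

*(ii) In a channel: $a$ drains to $E_0$, and the invasion from $a$ reaches $E_0$ before $E_1$.*

For example, take antipodal points in a thin round annulus. By symmetry, the two routes between them are equally likely. A suitable inversion makes one half of the annulus narrower than the other, and in the image the wider half is chosen with probability close to one.

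### 2.2 Forks

For a vertex $u$ of $T^\delta$, let $k_\ell(u)$ be the number of components of $T^\delta\setminus\{u\}$ that contain a vertex at distance at least $\ell$ from $u$. Call $u$ an *$\ell$-fork* if $k_\ell(u)\ge3$. Forks are counted with multiplicity $k_\ell(u)-2$, so a vertex with four long branches counts as two forks at distance zero.

**Theorem 2.2.** *For $0<\epsilon<1$,*

$$
\limsup_{\delta\to0}P\big[\text{the unit disc contains two $1$-forks within distance $\epsilon$ of each other}\big]\le C_1\epsilon^{C_0}. \tag{2.2}
$$

### 2.3 Proof of Theorems 1.1–1.3

*Proof of Theorems 1.1 and 1.2.* For $x\in U$ and a unit vector $e$, put

$$
g(x,e)=\frac{|\det D\varphi(x)|}{|D\varphi(x)e|}.
$$

We claim that $g$, evaluated on unit tangents, is nonconstant along some circle in $U$. Suppose not. Shrinking circles to a point shows that $g(x,e)$ does not depend on $e$. Hence $\varphi$ is conformal or anticonformal, with dilation factor $g(x)$. This factor is constant on every small circle, and so on $U$. Then $\varphi$ is a similarity, contrary to assumption.

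Parametrize such a circle by $c(s)$, with unit normal $n(s)$, and write $g(s)$ for the values of $g$ along it. Pick $s_1,s_2$ with $g(s_1)<g(s_2)$, and set $G=\sqrt{g(s_1)g(s_2)}$. Choose complementary closed arcs $I,I'$ containing $s_1,s_2$, respectively, in their interiors. There is a smooth positive function $f$ with

$$
f>1\text{ on }I,\quad f(s_1)=G/g(s_1),\qquad fg>G\text{ on }I',\quad f(s_2)=1.
$$

Indeed, the two prescribed values satisfy the relevant strict inequalities, and $f$ may be taken large elsewhere.

For small $\lambda>0$, the map $\Psi(s,t)=c(s)+\lambda t f(s)n(s)$ is an embedding into $U$. By (2.1), the widths of $\Psi$ and $\varphi\circ\Psi$ are $\lambda f$ and $\lambda fg$. Moreover,

$$
\min_I f>1\ge\min_{I'}f,\qquad \min_{I'}fg>G\ge\min_I fg .
$$

Apply Theorem 2.1(i) to both embeddings, exchanging $I$ and $I'$ for the second, and take $h$ small. This proves Theorem 1.1.

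For Theorem 1.2, make the same construction on a proper subarc of the circle, parametrized so that $0<s_1<s_a<s_2<1$, and apply Theorem 2.1(ii). ∎

*Proof of Theorem 1.3.* Suppose such subtrees exist. Then for some integer $N$ and every $\epsilon>0$, the following event occurs for all large $n$: the disc $B(0,N)$ contains two $(1/N)$-forks of $T^{\delta_n}$ within distance $\epsilon$. By scaling, a finite covering and (2.2), the upper limit of its probability is at most $C(N)\epsilon^{C_0}$. Apply Fatou's lemma, let $\epsilon\to0$, and take the union over $N$. ∎

## 3. Proof of Theorem 2.1

Let $O_r$ be the union of the closed discs of radius $r/2$ centered at the points of $Q_\delta$. Its complement $V_r$ is the *vacant set*. Let $v_r(x,y)$ be the probability that $V_r$ contains a path in an $x\times y$ rectangle joining the two sides that are a distance $x$ apart. This does not depend on the position or orientation of the rectangle.

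We use the following standard facts.

- Events concerning $O_r$ in regions more than $r$ apart are independent.
- Every edge of length at most $r$ lies in $O_r$.
- The centers of the discs meeting a connected compact subset of $O_r$ are joined to one another by $r$-chains of such centers.
- In a topological rectangle, either a connected compact subset of $O_r$ joins one pair of opposite sides, or a vacant path joins the other pair.
- In an annulus, either a vacant path joins the two boundary components, or a connected compact subset of $O_r$ separates them. We call such a subset an *occupied circuit*.

The plan is to choose $r$ so that the narrow route is very likely to be blocked somewhere. Blocking the wider route requires an additional, independent vacant crossing, and we show that this is unlikely.

Choose $w_1<w_2<w_3$ strictly between $\min_{I'}w$ and $\min_Iw$. Choose $\eta\in(0,1/4)$, a closed arc $I^+\supset I$, and a nondegenerate closed arc $J$ in the interior of $I'$, such that

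$$
(1-\eta)w>w_3\text{ on }I^+,\qquad (1+\eta)w<w_1\text{ on }J. \tag{3.1}
$$

In a ring, $I^+$ extends $I$ slightly at both ends. In a channel, it extends $I$ only beyond $s_a$. Put $K=6w_3$.

Fix $M>1$ and let $h<1/M$ be small. By Lemma 5.1, for all small $\delta$ there is $r<\sqrt\delta$ with

$$
v_r(2w_1h,Kh)=Mh. \tag{3.2}
$$

By Lemma 5.2, for any fixed $x,y>0$,

$$
v_r(xh,yh)=o(1). \tag{3.3}
$$

Here and below, $o(1)$ tends to zero as $h\to0$ with $M$ fixed, uniformly in small $\delta$. We always take $\delta$ so small that $\sqrt\delta$ is negligible compared with $h$.

*Step 1: A barrier across the narrow route.* Place at least $C_0/h$ rectangles, at mutual distances at least $h$, with centers on $\Psi(J\times\{0\})$. Each has length $Kh$ along the tangent and height $2w_1h$ along the normal.

By (3.1) and the uniform continuity of $D\Psi$, for small $h$ the two long sides of each rectangle lie on opposite sides of the enlarged tube

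$$
\Omega^+=\Psi\big(S\times(-(1+\eta)h,(1+\eta)h)\big).
$$

The rectangles are independent. By (3.2), with probability at least

$$
1-(1-Mh)^{C_0/h}\ge1-e^{-C_0M},
$$

one of them contains a vacant path $\beta$ joining its long sides. No edge of length at most $r$ meets $\beta$.

*Step 2: An occupied crossing along the wide route.* Put $h'=(1-\eta)h$ and $\Gamma=\Psi(I^+\times[-h',h'])$. For small $h$, the two long sides of $\Gamma$ are at distance at least $2w_3h$. To see this, note that two points on these sides at distance $O(h)$ have $s$-coordinates differing by $O(h)$. Their normal separation is then $2h'w(s)+o(h)$.

If $O_r$ does not cross $\Gamma$ lengthwise, a vacant path joins the long sides. Since $\Gamma$ is covered by $C_1/h$ discs of radius $h$, Lemma 5.3 bounds the probability of this by

$$
C_1h^{-1}\,v_r(2w_2h,Kh).
$$

A crossing of length $2w_2h$ contains crossings of the first $2w_1h$ and the last $(w_2-w_1)h$ of its rectangle. These two parts are more than $r$ apart. By independence, (3.2) and (3.3),

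$$
C_1h^{-1}v_r(2w_2h,Kh)\le C_1h^{-1}\cdot Mh\cdot v_r\big((w_2-w_1)h,Kh\big)=o(1). \tag{3.4}
$$

*Step 3: Attaching the endpoints.* In the coordinates $(s,t)$, we ask for two further occupied sets:

- a crossing from bottom to top of $[s_a-h/4,s_a+h/4]\times[-h',h']$;
- a circuit $\sigma_a$ between the squares of half-sides $h/4$ and $h/2$ centered at $(s_a,0)$.

If either is missing, there is a vacant path that starts within $C_1h$ of $a$ and travels a distance $C_0h$. By Lemma 5.3 and (3.3), this has probability $o(1)$. The transverse crossing meets both $\sigma_a$ and the crossing of Step 2. In a ring, make the same construction at $b$.

Let $\mathcal C$ be the set of points joined, by $r$-chains in $Q_\delta\cap\Omega_h$, to the centers of the discs meeting $\sigma_a$. In a ring, every disc meeting $\Gamma$ has its center in $\Omega_h$. Hence $\mathcal C$ contains the centers of the discs meeting $\sigma_b$.

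In a channel, $\mathcal C$ contains a point within $r$ of $E_0$. Indeed, follow a chain of centers from $\sigma_a$ along the occupied sets toward $E_0$. If the chain leaves $\Omega_h$, it can do so only through $E_0$, and we stop just before it does.

Finally, divide the parameter domain of $\Omega_h$ into cells of side comparable to $C_0\sqrt\delta$. With probability tending to one as $\delta\to0$, the image of every cell contains a particle. By (1.1), all edges of the free and wired trees then have length at most $\sqrt\delta$. Also, $q(a)$ and $q(b)$ are then within $\sqrt\delta$ of $a$ and $b$.

*Step 4: The route taken by the tree.* Assume all the events of Steps 1–3.

Consider first a ring. By Lemma 5.5, the first edge of $M^\delta_{\Omega_h}(a,b)$ that meets $\sigma_a$ has an endpoint $p\in\mathcal C$. Likewise, the last edge that meets $\sigma_b$ has an endpoint $p'\in\mathcal C$. By (1.1), the subpath from $p$ to $p'$ has no edge longer than $r$, so it avoids $\beta$. The rest of the curve stays within $C_1h$ of $\{a,b\}$, and also avoids $\beta$.

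The tree path and the central curve over $I$ therefore form a loop in $\Omega^+$ that avoids $\beta$. Since $\beta$ joins the two complementary components of $\Omega^+$, this loop has winding number zero about the hole. This is the event in (i).

Now consider a channel. As before, the first edge meeting $\sigma_a$ on the wired path from $q(a)$ to $\partial$ has an endpoint $p\in\mathcal C$. An $r$-chain joins $p$ to $\partial$, so by (1.1) the remaining edges have length at most $r$. The path cannot cross $\beta$, which separates $a$ from $E_1$ in $\Omega^+$. Thus $a$ drains to $E_0$.

Similarly, the first edge of the invasion that meets $\sigma_a$ has an endpoint in $\mathcal C$. From then until all of $\mathcal C$ is invaded, some edge of length at most $r$ leaves the invaded set. All edges added during this period therefore have length at most $r$ and avoid $\beta$. So the invasion reaches $E_0$ before $E_1$.

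We have shown that $\liminf_{\delta\to0}P[F]\ge1-e^{-C_0M}-o(1)$. Let $h\to0$ and then $M\to\infty$. ∎

## 4. Proof of Theorem 2.2

We reveal the tree one branch at a time. The information that a given subtree belongs to $T^\delta$ only makes the remaining particles sparser. It is therefore unlikely that a later branch reaches a small neighborhood of a fork already found.

This conditioning is in the spirit of lowest-crossing arguments in percolation, and [MSF] likewise conditions on one invasion to study a second. The use of occupied circuits to bound the lengths of tree edges goes back to [CCN] and [ABNW].

By scaling and a finite covering, it suffices to prove (2.2) for pairs of $4$-forks in $B(0,1/2)$. Let $D=B(0,3)$. Enumerate $Q_\delta\setminus D$ as $z_1,z_2,\dots$ in order of distance from the origin. Let $S_i$ be the subtree of $T^\delta$ spanned by $z_1,\dots,z_i$.

For $i\ge2$, the tree $S_i$ is obtained from $S_{i-1}$ by adding a path $\gamma_i$ from a vertex $u_i\in S_{i-1}$ to $z_i$. Call $i$ an *attachment* if this path is nontrivial. A vertex in $D$ has degree two when it first appears, and each attachment at that vertex raises its degree by one. Hence a $4$-fork $u\in B(0,1/2)$ equals $u_i$ for at least $k_4(u)-2$ attachments $i$. So it suffices to bound the probability of

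$$
F_\epsilon=\{\text{there are attachments }i<i'\text{ with }u_i,u_{i'}\in B(0,1/2)\text{ and }|u_i-u_{i'}|\le\epsilon\}.
$$

Let $\mathcal F_i$ be generated by $Q_\delta\setminus D$ and $S_i$. These $\sigma$-fields increase, since $S_i$ and the points $z_j$ determine all earlier subtrees. Let $Q^{(i)}$ be the set of particles in $D$ that are not vertices of $S_i$.

**Lemma 4.1.** *Let $\mathcal A$ be an increasing set of finite configurations in $D$, which may be chosen in an $\mathcal F_i$-measurable way. Let $Q'$ be an independent Poisson process of density $\delta^{-2}$ in $D$. Then*

$$
P[Q^{(i)}\in\mathcal A\mid\mathcal F_i]\le P[Q'\in\mathcal A\mid\mathcal F_i].
$$

*Proof.* Condition throughout on $Z=Q_\delta\setminus D$. For finite $X\subset D$, let $\mathcal S(X)$ be the countable set of finite trees $s$ with the following properties: the vertex set of $s$ is the union of $X$ and a subset of $Z$; it contains $z_1,\dots,z_i$; and every leaf is among these $i$ points.

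Almost surely, exactly one pair $(X,s)$ with $X\subset Q_\delta\cap D$ and $s\in\mathcal S(X)$ satisfies $s\subset T^\delta$. For this pair, $s=S_i$. Define

$$
\mathcal N(s)=\{Y\subset D\text{ finite}:\ s\subset T(Z\cup X\cup Y)\}.
$$

By (0.1), this is a decreasing set of configurations. For measurable $f\ge0$, the multivariate Mecke formula [LP, Chapter 4] gives

$$
E\big[f(S_i);\,Q^{(i)}\in\mathcal A(S_i)\big]
=\sum_{n\ge0}\frac{\delta^{-2n}}{n!}\int_{D^n}\sum_{s\in\mathcal S(X)}f(s)\,P[Q'\in\mathcal N(s)\cap\mathcal A(s)]\,dX .
$$

By the Harris inequality for Poisson processes [LP, Chapter 20], the last probability is at most $P[Q'\in\mathcal N(s)]\,P[Q'\in\mathcal A(s)]$. Applying the Mecke formula again bounds the right side by $E[f(S_i);\,Q'\in\mathcal A(S_i)]$. ∎

*Step 1: Choice of $r$.* Let $\theta_r(m)$ be the probability that a vacant path joins the circles of radii $m$ and $2m$ about the origin. Let $c_*$ be the constant of Lemma 5.4.

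Fix integers $k,j\ge1$ with $2\epsilon\le10^{-(k+j)}$, and put $m=10^{-k}$. By Lemma 5.1, for small $\delta$ there is $r<\sqrt\delta$ with $\theta_r(m)=c_*$. We may assume $r<\epsilon/10$.

By Lemma 5.4(i), if $\theta_r(m')\le c_*$ and $m'\ge r$, then $\theta_r(10m')\le\theta_r(m')/2$. It follows that

$$
\theta_r(1)\le2^{-k},\qquad \theta_r(10^{-l}m)\ge c_*\quad(0\le l\le j). \tag{4.1}
$$

By Lemma 5.4(ii), each annulus with radii $1.2\cdot10^{-l}m$ and $1.8\cdot10^{-l}m$, for $0\le l\le j$, contains a vacant circuit with probability at least an absolute constant $c\in(0,1)$. For a common center, these events are independent. An $r$-chain cannot cross a vacant circuit. Hence, for every $x$,

$$
P[\text{an $r$-chain goes from }B(x,m+r)\text{ to outside }B(x,2m)]\le1-c, \tag{4.2}
$$

$$
P[\text{an $r$-chain goes from }B(x,2\epsilon)\text{ to outside }B(x,2m)]\le(1-c)^j. \tag{4.3}
$$

*Step 2: Long branches have short edges.* Let $G$ be the event that $O_r$ contains a circuit between the circles of radii $1$ and $2$. By (4.1), $P[G^c]\le2^{-k}$.

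Suppose $G$ occurs, and let $i$ be an attachment with $u_i\in B(0,1/2)$. Both $\gamma_i$ and the path in $S_{i-1}$ from $u_i$ to $z_1$ meet the circuit. By Lemma 5.5, they contain vertices $p$ and $p'$, respectively, each within $r$ of the center of a disc meeting the circuit. Thus $|p|\ge1-2r$, and an $r$-chain joins $p$ to $p'$.

The tree path from $p$ to $p'$ passes through $u_i$. By (1.1),

$$
\text{the part of $\gamma_i$ from $u_i$ to a vertex of norm at least $1-2r$ is an $r$-chain.} \tag{4.4}
$$

*Step 3: Counting attachments.* Cover $B(0,1/2)$ by at most $C_1m^{-2}$ discs $B(x,m)$ with $|x|\le1/2$. For one of these centers $x$, call an attachment $i$ *$x$-short* if $u_i\in B(x,m)$ and $\gamma_i$, up to its first vertex outside $B(x,2m)$, is an $r$-chain. This property is $\mathcal F_i$-measurable.

Let $\tau_1<\tau_2<\cdots$ be the $x$-short attachments, with $\tau_n=\infty$ if there are fewer than $n$. Suppose $\tau_n=i$ and $\tau_{n+1}<\infty$. Apart from its initial vertex, $\gamma_{\tau_{n+1}}$ is disjoint from $S_i$. So $Q^{(i)}$ contains a chain as in (4.2).

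Apply Lemma 4.1 and sum over $i$. This gives $P[\tau_{n+1}<\infty]\le(1-c)P[\tau_n<\infty]$, and therefore

$$
\sum_{n\ge1}P[\tau_n<\infty]\le1/c. \tag{4.5}
$$

*Step 4: Two nearby attachments.* On $F_\epsilon\cap G$, take $i<i'$ as in the definition of $F_\epsilon$. By (4.4), $i$ is $x$-short for some center $x$, so $i=\tau_n$ for some $n$. Applying (4.4) to $i'$ shows that $Q^{(i)}$ contains an $r$-chain from $B(u_i,2\epsilon)$ to outside $B(u_i,2m)$.

By Lemma 4.1 and (4.3), the existence of such a chain has conditional probability at most $(1-c)^j$ given $\mathcal F_i$. Sum over $i$, $n$ and $x$, using (4.5):

$$
\limsup_{\delta\to0}P[F_\epsilon]\le2^{-k}+C_1\,100^{k}(1-c)^j. \tag{4.6}
$$

Choose an integer $L$ with $100(1-c)^L\le1/2$. Put $j=Lk$, where $k$ is the largest integer with $2\epsilon\le10^{-(L+1)k}$. For small $\epsilon$, the right side of (4.6) is at most $C_12^{-k}\le C_1\epsilon^{C_0}$. Increasing $C_1$ covers the remaining values of $\epsilon$. ∎

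## 5. Technical Lemmas

**Lemma 5.1.** *Fix a rectangle or a round annulus. Its vacant crossing probability is continuous in $r>0$ and tends to one as $r\to0$. At $r=\sqrt\delta$, it tends to zero as $\delta\to0$.*

*Proof.* For fixed $r$, almost surely only finitely many circles come near the region. They are in general position with respect to one another and the boundary: there are no tangencies, no triple intersections, and no circles through corners. So the crossing event is unchanged by a sufficiently small change in $r$, and continuity follows by bounded convergence.

As $r\to0$, a fixed crossing segment is vacant with probability tending to one. For $r=\sqrt\delta$, the whole region is covered with probability tending to one as $\delta\to0$. ∎

The next lemma rests on the following theorem of Köhler-Schindler and Tassion [KT, Theorem 1].

*For each $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ with this property. Consider any positively associated bond percolation on $\mathbb Z^2$ that is invariant under the symmetries of the lattice. If $[-n,n]\times[-\rho n,\rho n]$ is crossed horizontally with probability $p$, then $[-\rho n,\rho n]\times[-n,n]$ is crossed horizontally with probability at least $\psi_\rho(p)$.*

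**Lemma 5.2.** *For $x,y,x',y'>0$, there is an increasing homeomorphism $\psi$ of $[0,1]$ such that, for all $h,r,\delta>0$,*

$$
v_r(x'h,y'h)\ge\psi\big(v_r(xh,yh)\big).
$$

*Proof.* Put $m=\min(x,y')h$. Choose an integer $\rho$, depending only on $x,y,x',y'$, with $\rho m\ge\max(x',y)h$. By monotonicity,

$$
v_r(xh,yh)\le v_r(m,\rho m),\qquad v_r(\rho m,m)\le v_r(x'h,y'h).
$$

Declare an edge of $(m/2n)\mathbb Z^2$ open if it lies in $V_r$. This percolation is invariant, and it is positively associated by the Harris inequality. Since $V_r$ is open, its two crossing probabilities converge as $n\to\infty$ to $v_r(m,\rho m)$ and $v_r(\rho m,m)$. The cited theorem gives the claim with $\psi=\psi_\rho$. ∎

**Lemma 5.3.** *Let $0<x<x'$, and let $W$ be covered by $N$ discs of radius $h$. The probability that a vacant path starts in $W$ and reaches distance $x'h$ from its starting point is at most $C(x,x')\,N\,v_r(xh,3x'h)$.*

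*Proof.* Put $\eta=(x'-x)/4$. Let the path start at $z$, and stop it at the first point $z'$ with $|z'-z|=x'h$.

Choose $z_0$ within $\eta h$ of $z$ from a fixed net of at most $C(x,x')N$ points. Choose a unit vector $e$, from a fixed finite set depending only on $x,x'$, with $(z'-z)\cdot e\ge(x'-\eta)h$.

In coordinates centered at $z_0$, the $e$-coordinate of the path goes from at most $\eta h$ to at least $(x'-2\eta)h$. The other coordinate stays within $(x'+\eta)h$ of zero. Since $x'-3\eta\ge x$ and $2(x'+\eta)\le3x'$, the path crosses an $xh\times3x'h$ rectangle determined by $(z_0,e)$. Take a union bound. ∎

Part (i) of the next lemma is a standard renormalization inequality; see, for example, [Go].

**Lemma 5.4.** *There are absolute constants $c_*,c\in(0,1)$ such that the following hold whenever $m\ge r$.*

*(i) $\theta_r(10m)\le\theta_r(m)^2/(2c_*)$.*

*(ii) If $\theta_r(m)\ge c_*$, then with probability at least $c$ there is a vacant circuit around the origin between the circles of radii $1.2m$ and $1.8m$.*

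*Proof.* (i) Cover each of the circles of radii $12m$ and $18m$ by $N$ discs of radius $m$ centered on it, where $N$ is an absolute constant. A vacant path from radius $10m$ to radius $20m$ crosses the annuli of radii $m$ and $2m$ around one center on each circle. These two annuli are at least $2m>r$ apart, so the crossings are independent. Hence $\theta_r(10m)\le N^2\theta_r(m)^2$. Take $c_*=1/(2N^2)$.

(ii) A path from radius $m$ to radius $2m$ starts in $[-m,m]^2$ and leaves $[-1.4m,1.4m]^2$. It therefore crosses one of four $0.4m\times2.8m$ rectangles the short way, so $v_r(0.4m,2.8m)\ge c_*/4$.

By Lemma 5.2, $v_r(2.5m,0.04m)$ is bounded below by an absolute positive constant. Four such rectangles form the frame between the squares of half-sides $1.21m$ and $1.25m$, and this frame lies in the required annulus. By the Harris inequality, all four are crossed lengthwise with probability bounded below. The four crossings contain a circuit. ∎

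**Lemma 5.5.** *Let $\{q,q'\}$ be an edge between particles in any of the trees of Subsection 1.1, or in $T^\delta$. Let $p$ be a particle of the same tree. If the segment $\overline{qq'}$ comes within $r/2$ of $p$, then $q$ or $q'$ is within $r$ of $p$.*

*Proof.* The point $p$ is not in the open disc with diameter $\overline{qq'}$, since otherwise the sequence $q,p,q'$ would violate (0.1). If the point of the segment nearest to $p$ is an endpoint, we are done.

Otherwise, that point is at distance $t\le r/2$ from $p$ and divides the segment into lengths $l\le l'$. Because $p$ is outside the open disc, $t^2\ge ll'\ge l^2$. The nearer endpoint is then at distance $\sqrt{t^2+l^2}\le r/\sqrt2$ from $p$. ∎
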